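\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\W}{\mathbb W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\supp}{supp}

\title[Inverse problems for general nonlinear wave equations]{An Inverse Problem for General Nonlinear Wave Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

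\begin{document}

\begin{abstract}
We ask which nonlinear wave equations can be recovered from local measurements. Take any smooth scalar hyperbolic equation of second order, in three or more space dimensions, that is nowhere equivalent to a linear one. We show that its source-to-solution map determines the light cones in the causal diamond. Outside an explicit exceptional class it determines the equation itself, up to a contact transformation, near every observed solution. Within that class uniqueness can fail. As an application we recover time-dependent, non-analytic constitutive laws in nonlinear acoustics.
\end{abstract}

\maketitle

\section{Introduction}

Intense ultrasound changes the sound speed of the tissue that it crosses, and several imaging methods rely on this effect. In a bounded smooth domain $\Omega\subset\R^3$, with $x=(t,x')$, the pressure is commonly modeled by an equation of the form
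\begin{equation}\label{eq_ac}
\begin{aligned}
\varrho(x,p)\p_t^2p+H(x,p,\p_tp)-\Delta p&=0&&\text{in }(0,T)\times\Omega,\\
p&=\phi&&\text{on }(0,T)\times\p\Omega,\\
p&=0&&\text{for }t\le0,
\end{aligned}
\end{equation}
where $\varrho>0$ and $H(x,0,0)=0$. The Westervelt equation and the model of Kaltenbacher and Rundell \cite{KR} are examples. The data is the Dirichlet-to-Neumann (DN) map $\Lambda\phi=\p_\nu p$, defined for those $\phi$ that produce a smooth solution.

The Westervelt coefficient is recovered in \cite{AUZ}. Uhlmann and Zhang \cite{UZ} recover a nonlinearity given by a power series in $p$, under a convexity condition, when the sound speed is known or independent of time. These works prescribe the form of the equation and use that form to show that waves interact. Here we prescribe no form, and we deduce the interaction from the mere fact that the equation cannot be made linear.

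\subsection{Main Results}
We begin with \eqref{eq_ac}. Its coefficients are smooth for $x\in\R^{1+3}$ and $p$ in an open interval containing $0$, and $\varrho(x,0)$ has a positive lower bound. A solution $p$ defines the metric $\varrho(x,p)^{-1}dt^2-(dx')^2$. Consider the points of $(0,T)\times\Omega$ lying both in the chronological future and in the chronological past of $(0,T)\times\p\Omega$. Let $\W(p)$ consist of those that can be joined to the boundary through such points with $t$ fixed.

\begin{thm}\label{thm_ac}
Let $(\varrho_j,H_j)$, $j=1,2$, agree for $x'\notin\Omega$, and let $\p_p\varrho_j\ne0$ on a dense set. Let $\mathcal O$ be a $C^\infty$-open set of boundary values, and suppose $\Lambda_2\phi$ is defined and equals $\Lambda_1\phi$ for all $\phi\in\mathcal O$ in the domain of $\Lambda_1$. Let $p_s$, $0\le s\le1$, be a smooth family of solutions of the first equation with boundary values in $\mathcal O$ and $p_0=0$. If $x\in\W(p_s)$ for all $s$, then
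\[
\varrho_1=\varrho_2\ \text{ near }(x,p_1(x)),\qquad H_1=H_2\ \text{ near }(x,p_1(x),\p_tp_1(x)).
\]
\end{thm}

No analyticity, smallness, convexity or nontrapping is assumed, and the unknown sound speed may depend on time.

This is an instance of a result for arbitrary equations. Let $n\ge3$, $M=(-1,T]\times\R^n$ and $V=(0,T)\times U$, where $U\subset\R^n$ is any nonempty bounded open set. We write $j^ku$ for the $k$-jet of $u$ and consider
\begin{equation}\label{eq_F}
F(x,u,\p u,\p^2u)=f\ \text{ in }M,\qquad u=\bar u\ \text{ for }t\le0 .
\end{equation}
Here $F$ is smooth and real on an open subset of the jet space $J^2M$, and $g^{ij}=\p F/\p u_{ij}$ has signature $(+,-,\dots,-)$. Both $F$ and $\bar u$ are unknown.

Sources belong to the closure of $C_c^\infty((0,T]\times U)$ in $C^\infty(M)$. A source is \emph{admissible} if \eqref{eq_F} has a smooth solution $u^f$ whose metric $g^f$ has spacelike time slices and bounded propagation speed, and makes $\p_t$ timelike on $\overline V$. The source-to-solution map and the causal diamond are
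\[
Lf=u^f|_V,\qquad \D^f=I^+(V)\cap I^-(V),
\]
where $I^\pm$ are the chronological future and past for $g^f$. We fix an open set $\cS$ of admissible sources, which need not contain $0$, and put $\cX=\{(x,f):f\in\cS,\ x\in\D^f\}$.

A \emph{contact transformation} is a local diffeomorphism of $J^1M$ that preserves $\theta=du-u_idx^i$ up to a factor. It acts on $2$-jets, and it takes solutions of one second order equation to solutions of another. Changes of coordinates, substitutions $u\mapsto\tilde u(x,u)$, and hodograph and Legendre transformations are examples. Such changes of variables, made away from $V$, are the natural gauge of the problem. We call $F$ \emph{nowhere linearizable} if no nonempty open subset of $\{F=0\}$ is taken by a contact transformation into a linear, possibly inhomogeneous, equation.

The exceptional class is defined by the way the light cones respond to a wave. Let $P$ be the linearization of $F$ at $u^f$, and let $E$ be the bundle of quadratic forms on $T^*M$ modulo $g$. Define $E$-valued differential operators on functions and on vector fields by
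\[
Av=\big[\p_\epsilon\, g(j^2(u^f+\epsilon v))|_{\epsilon=0}\big],\qquad KY=[\mathcal L_Yg].
\]
A term $KZ$ in $A$ only moves points, and a term $SP$ vanishes on waves. In Section \ref{sec_cones} we remove such terms by a decomposition $A=A^\flat+KZ+SP$. Let $m(x,f)\in\{-\infty,0,1,2\}$ be the order of $A^\flat$ at $x$. Its principal symbol defines
\[
\sigma(\xi)\in\coker K(\xi),\qquad 0\neq\xi\in Q=\{\xi\in\C^{n+1}:g^{ij}\xi_i\xi_j=0\}.
\]

\begin{assumption}\label{assum}
One of the following holds.
\begin{enumerate}
\item[(A1)] There is no nonempty open subset of $\cX$ on which $m\ge0$ is constant and at each point of which $\sigma$ vanishes on a hypersurface of $Q$.
\item[(A2)] The order $m\ge0$ is constant on $\cX$. At each point and for each $\kappa\in Q\setminus0$, the covectors $\xi\in Q\cap\kappa^\perp$ with $\sigma(\xi)\ne0$ span $\kappa^\perp$.
\end{enumerate}
\end{assumption}

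Condition (A1) does not ask the nonlinearity to be nonzero anywhere. It only excludes equations whose cones respond to a wave through one particular derivative of it. It holds for all equations $g^{ij}(x,u)u_{ij}+\beta(x,u,\p u)=f$, and for all quasilinear equations that satisfy the null condition, such as that of timelike minimal hypersurfaces. Condition (A2) allows such a derivative if it is not a null derivative. It holds for all equations that are genuinely nonlinear in the sense of Lax, such as the Kuznetsov equation. See Section \ref{sec_cones}.

Our main result is the following.

\begin{thm}\label{thm_main}
Let $F_1,F_2$ be nowhere linearizable, and suppose $L_1=L_2$ on an open set $\cS$ of sources admissible for both. Let $f\in\cS$.
\begin{enumerate}[(a)]
\item There is a conformal diffeomorphism $\Phi_f:(\D_1^f,g_1^f)\to(\D_2^f,g_2^f)$ which is the identity on $V$.
\item Suppose also that $F_1$ satisfies Assumption \ref{assum}. Then there is a contact diffeomorphism $\Psi_f$ between neighborhoods of $j^1u_1^f(\D_1^f)$ and $j^1u_2^f(\D_2^f)$ such that
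\[
\Psi_f\circ j^1u_1^f=j^1u_2^f\circ\Phi_f .
\]
It is the identity near $j^1u_1^f(V)$, and it takes the equation $F_1=f$ to the equation $F_2=f$ in a neighborhood of $j^2u_1^f(\D_1^f)$.

If $f_s$, $s\in\R^N$, is a smooth family with $f_0=f$, and $x_0\in\D_1^f$, then $\Psi_{f_s}$ and $\Psi_f$ have the same germ at $j^1u_1^{f_s}(x)$ for $(x,s)$ near $(x_0,0)$.
\end{enumerate}
\end{thm}

The last statement says that one transformation is continued along all the observed solutions. We do not claim that this continuation is single-valued.

Assumption \ref{assum} cannot be dropped.

\begin{thm}\label{thm_cex}
For $n=3$ there are a set $V$ and two nowhere linearizable quasilinear equations with $L_1=L_2$ near $f=0$, for which the conclusion of Theorem \ref{thm_main}(b) is false. Both have $m=1$ everywhere, and Lax's condition fails for them in only one null direction.
\end{thm}

We leave open the case where (A1) fails and $m$ is not constant.

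The use of nonlinear interaction in inverse problems is due to Kurylev, Lassas and Uhlmann \cite{KLU}, who determined the conformal class for a quadratic semilinear equation. Analytic semilinear terms and potentials are recovered in \cite{LUW,LLPT,CLZ}, and derivative nonlinearities are studied in \cite{WZ,Na}. A non-analytic semilinear term is recovered in Minkowski space in \cite{SS}, and a background flow for the Euler equations in \cite{UYZ}. For counterexamples in the linear problem, see \cite{OS}.

The closest work to Theorem \ref{thm_main}(a) is \cite{FLO}. It proves that conclusion for power nonlinearities and for a class of quasilinear equations with a nondegenerate cubic term. We take the interaction of three waves from \cite{CLOP,FLO}, and Section \ref{sec_conf} is a variant of the geometric arguments of \cite{KLU,FLO}. Linearizing at every solution goes back to \cite{Is}, and differentiating the resulting diffeomorphism with respect to the data to \cite{SU}. See \cite{JNS} for general semilinear elliptic equations. The factorization of residues at complex momenta comes from the theory of scattering amplitudes \cite{BC}, and Proposition \ref{pp_int} is in the spirit of Aks' theorem \cite{Aks}. Theorem \ref{thm_cex} uses a Darboux transformation \cite{MS}.

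The paper is arranged as follows. Sections \ref{sec_well} and \ref{sec_prelim} contain the direct problem and the preliminaries. In Section \ref{sec_three} we prove that waves interact unless the equation is linearizable. We recover the conformal class in Section \ref{sec_conf}, the linearized operator in Section \ref{sec_lower}, and the nonlinear equation in Section \ref{sec_non}. Section \ref{sec_cex} gives the counterexample.

\section{Local well-posedness}\label{sec_well}

We use the standard uniqueness and Cauchy stability of smooth solutions, see \cite[Section 6.4]{Ho2} and \cite[Chapter 16]{Ta}. The fully nonlinear case reduces to a quasilinear system by differentiating the equation.

\begin{pp}
The solution $u^f$ is unique, and the admissible sources form an open set. The map $f\mapsto u^f$ is continuous in $C^\infty$ and takes smooth finite-dimensional families to smooth families. Its derivative in the direction $h$ is $Gh$, where $G$ is the causal inverse of $P$.
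\end{pp}

From now until Section \ref{sec_cex}, the equations are as in Theorem \ref{thm_main}.

\begin{lm}\label{lm_V}
If $x\in V$ and $f\in\cS$, then $F_1=F_2$ near $j^2u_1^f(x)=j^2u_2^f(x)$.
\end{lm}

\begin{proof}
For small $\psi\in C_c^\infty(V)$, the function $u=u_1^f+\psi$ is the solution for the source $f'=F_1(j^2u)\in\cS$. Hence $u_2^{f'}=u$ in $V$, and $F_2(j^2u)=F_1(j^2u)$ there. The jets $j^2u(x)$ fill a neighborhood of the given one.
\end{proof}

\section{Preliminaries}\label{sec_prelim}

We write $\la\xi,\zeta\ra=g^{ij}\xi_i\zeta_j$ and $g(\xi)=\la\xi,\xi\ra$, also for complex covectors. Symbols are formed by replacing $\p$ with $\xi$. The large parameter is $\mu=i\lambda$, $\lambda\to+\infty$. Derivatives of $L$ are extended to complex sources by multilinearity.

\subsection{Lorentzian geometry}
The region $t<T$ is globally hyperbolic, and we use the causality theory of \cite{BEE}, with $J^\pm$ the causal future and past. The set $\D^f$ is causally convex, contains $V$, and each of its components meets $V$. The set $\cX$ is open. For $0\le t(x)<T$ and $z\in U$, let
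\[
\tau(x,z)=\inf\{t\in(0,T):(t,z)\in J^+(x)\},
\]
with $\tau=T$ if the set is empty. Let $t(x)>0$. We call $z$ \emph{regular} for $x$ if $\tau<T$, $(\tau,z)\ne x$, there is only one causal curve from $x$ to $(\tau,z)$, and its endpoints are not conjugate. This curve is a \emph{regular outgoing ray}. Reversing time, we obtain the latest departure time $\tau^-(x,z)$ and the \emph{regular incoming rays}.

\begin{lm}\label{lm_tau}
The function $\tau$ is continuous in $(x,z,f)$. The regular $z$ are dense in $\{\tau(x,\cdot)<T\}$. Regularity is an open condition on $(x,z,f)$, and where it holds $\tau$ is smooth. There $d_x\tau$ is a nonzero null covector tangent to the ray, and its direction is an open function of $z$. If $\tau(x,\cdot)=\tau(y,\cdot)$ near a regular $z$, then $x=y$.
\end{lm}

\begin{proof}
The lines $(0,T)\times\{z\}$ are timelike, the causal relation is closed and the chronological relation is open. This gives continuity. If $\tau<T$ and $(\tau,z)\neq x$, then $(\tau,z)$ ends an achronal null geodesic from $x$. Slightly earlier points of that geodesic lie in $V$ and precede the cut point, which gives density.

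Near a regular triple, every achronal null geodesic from $x$ to the line is close to the given ray, by compactness and uniqueness. As there are no conjugate points, the implicit function theorem gives openness, smoothness and the claim about directions. The first variation formula identifies $d_x\tau$.

In the last statement, the graph of $\tau(x,\cdot)$ is a smooth null hypersurface contained in $\p J^+(x)$ and in $\p J^+(y)$. Its generators extend backward achronally to $x$, and also to $y$. If $x\ne y$, two different null geodesics join these points and remain achronal beyond the later one. This is impossible.
\end{proof}

\subsection{The complex light cone}
We use some classical facts on quadrics, see \cite[Exercises II.6.5 and III.5.5]{Ha}. The cone $Q$ is irreducible and normal, and every open piece of the real cone is Zariski dense in it. A homogeneous rational function on $Q$ with no polar hypersurface is a polynomial. In particular it is constant in degree $0$ and zero in negative degree.

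A plane contained in $Q$ is called \emph{isotropic}. A conic hypersurface of $Q$ invariant under conjugation is the zero set of a homogeneous polynomial, so it meets every isotropic plane in at least a line. By semicontinuity of dimension, it is a closed condition on a system of homogeneous polynomials to vanish on some hypersurface of $Q$.

Put $s_{ij}=\la\xi_i,\xi_j\ra$ and
\begin{align*}
X_2&=\{(\xi,\zeta)\in Q^2:\la\xi,\zeta\ra=0\},\\
\overline X&=\{(\xi_1,\xi_2,\xi_3)\in Q^3:\xi_0:=-\xi_1-\xi_2-\xi_3\in Q\},\\
X&=\overline X\cap\{s_{12}s_{13}s_{23}\ne0\}.
\end{align*}

\begin{lm}\label{lm_X}
\begin{enumerate}[(a)]
\item The defining equations of $X_2$ generate its ideal. The linearly independent pairs are dense in $X_2$, and form one orbit of $SO(n+1,\C)$ or two conjugate orbits.
\item The variety $X$ is smooth, irreducible and dense in $\overline X$, and the four polynomials $g(\xi_j)$ generate its ideal. If one $\xi_j\ne0$ is fixed, the fiber of $X$ is irreducible and dense in that of $\overline X$, and each other $\xi_i$ ranges over a dense subset of $Q$.
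\end{enumerate}
\end{lm}

\begin{proof}
The dependent pairs have dimension $n+1<2n-1$, and at the other points of $X_2$ the three equations have independent differentials. So $X_2$ is a reduced complete intersection. By Witt's theorem the independent pairs form one orbit if $n\ge4$. If $n=3$ there are two families of isotropic planes, and in Lorentzian signature conjugation exchanges them.

The last equation of $\overline X$ is $s_{12}+s_{13}+s_{23}=0$. Solving it for the scale of $\xi_3$ identifies $X$ with an open subset of $(Q\setminus0)^2\times\mathbb PQ$. The part of $\overline X$ where $s_{12}=0$ has dimension at most $\max(3n-2,2n)$, the second number accounting for $\xi_1+\xi_2=0$. This is less than $3n-1$, so $\overline X$ is a reduced irreducible complete intersection. The same argument applies to the fibers, with all dimensions lowered by $n$.
\end{proof}

Working in an orthonormal frame, one can divide by these generators smoothly in $x$.

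\subsection{The variation of the light cones}\label{sec_cones}
The symbol $K(\xi)y$ is the class of the form $\zeta\mapsto-2\la\xi,\zeta\ra\zeta(y)$. It is injective for all complex $\xi\ne0$, since $g$ is irreducible. For $j\le2$, let $N_j$ be the bundle of $E$-valued homogeneous polynomials of degree $j$ of the form $K(\xi)Z(\xi)+S(\xi)g(\xi)$. Here $Z$ and $S$ are unique, and normality of $Q$ gives
\begin{equation}\label{eq_N}
a\in N_j\quad\Longleftrightarrow\quad a(\xi)\in\ran K(\xi)\ \text{ for all }\xi\in Q\setminus0 .
\end{equation}
It is enough to check the right side on an open piece of the real cone.

Let $N_j^\perp$ be the Euclidean orthogonal complement. Proceeding from the top order down, we write any $E$-valued operator $A$ of order at most two uniquely as
\[
A=A^\flat+KZ+SP,\qquad A_j^\flat\in N_j^\perp .
\]
Here $A_j^\flat$ is the homogeneous part of degree $j$, $Z$ has order at most one, and $S$ has order zero. For the operator $A$ of the introduction, all coefficients are smooth functions of a finite jet of $u^f$. On open sets where $m$ is constant, $m$ and $\sigma$ do not depend on the choice of complements.

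We can now verify the examples. If $m=0$ and $\sigma(\xi)=0$, then the form $A_0^\flat$ vanishes on $Q\cap\xi^\perp$. These sets cover $Q$ when $\xi$ runs over a hypersurface, so $\sigma$ cannot vanish on one.

Next, evaluation at $\xi$ kills $\ran K(\xi)$, so $d(\xi)=\sigma(\xi)(\xi)$ is well defined. For a quasilinear equation with $m=1$ it equals $(\p g^{ij}/\p u_k)\xi_i\xi_j\xi_k$. Suppose $\sigma$ then vanishes on a hypersurface. Dividing, and using $H^1(\mathbb PQ,\mathcal O(k))=0$, we get $\sigma(\xi)=\ell(\xi)A'$ with $\ell$ linear and $0\ne A'\in E$. So $d\not\equiv0$, and the null condition fails.

Finally, Lax's condition says that $d\ne0$ on the real null cone, with $m$ constant. If $\kappa\in Q$ is a multiple of a real covector, the points of $Q\cap\kappa^\perp$ near $\kappa$ span $\kappa^\perp$. Otherwise $\operatorname{Re}\kappa$ and $\operatorname{Im}\kappa$ span a spacelike plane. The real null covectors orthogonal to it, with small multiples of $\kappa$ added, span $\kappa^\perp$. This gives (A2).

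\subsection{Gaussian beams and geometric optics}
A \emph{forward ray} is a null geodesic from a point of $V$ to $t=T$, with a parallel covector $\xi\neq0$ tangent to it. Along it there is a Gaussian beam
\begin{equation}\label{eq_beam}
v\sim e^{\mu\varphi}(b_0+\mu^{-1}b_1+\cdots),\qquad Pv=O(\lambda^{-\infty}),
\end{equation}
supported in a thin tube. On the ray $d\varphi=\xi$ and $b_0\ne0$, and $\operatorname{Im}\varphi$ is comparable to the squared distance from the ray. See \cite{Ra,FLO}.

Let $\chi(t)$ rise from $0$ to $1$ just before the ray starts. Then $h=[P,\chi]v$ is supported in $V$, and $Gh=\chi v+O(\lambda^{-\infty})$. By Lemma \ref{lm_V}, the same source $h$ produces a beam for both equations. The two beams agree in $V$, and therefore
\begin{equation}\label{eq_rays}
\text{corresponding rays of $g_1$ and $g_2$ have the same intersection with $V$.}
\end{equation}
The same statements hold for \emph{backward rays}, which end in $V$, and the transpose $P^t$.

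Along a regular incoming ray to $x\in\D^f$, we may instead use a multiple of the real phase $\tau^-(\cdot,z)$ and cut off just after the ray starts. We obtain polynomially bounded sources, vanishing near $x$, for which \eqref{eq_beam} holds in a full neighborhood of $x$. The covectors $d\varphi(x)$ fill an open piece $O_x$ of the real cone.

\begin{lm}\label{lm_jets}
Let $(x,f)\in\cX$, and consider the waves $v=Gh$ with $h=0$ near $x$. Their jets $j^2v(x)$ fill the hyperplane $Pv(x)=0$. If $x\notin\overline V$, a differential operator that annihilates all these waves near $x$ has the form $SP$ there.
\end{lm}

\begin{proof}
The principal symbol of an annihilating operator, or of an annihilating functional on jets, vanishes on $O_x$. It is therefore divisible by $g$. Subtract a multiple of $P$ and repeat.
\end{proof}

\section{The nonlinear interaction of three waves}\label{sec_three}

\subsection{The amplitude}
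Let $B$ and $C$ be the second and third derivatives of $u\mapsto F(j^2u)$ at $u^f$. Put $v_i=Gh_i$ for $i=1,2,3$, and $v_0=G^th_0$. Define
\[
v_{ij}=-GB(v_i,v_j),\qquad \cT(v_1,v_2,v_3)=C(v_1,v_2,v_3)+\sum B(v_{ij},v_k),
\]
with the sum over the three pairs $\{i,j\}$. Differentiating \eqref{eq_F} three times gives
\[
I:=\int v_0\,\cT(v_1,v_2,v_3)\,dx=-\int h_0\,D^3L(f)(h_1,h_2,h_3)\,dx .
\]
Thus $I_1=I_2$.

Take beams along forward rays $\gamma_1,\gamma_2,\gamma_3$ on different geodesics and a backward ray $\gamma_0$. Two of the forward rays cross at finitely many points, and there $g(\xi_i+\xi_j)=2s_{ij}\ne0$. Repeated division by this symbol constructs $v_{ij}$, modulo $O(\lambda^{-\infty})$, with phase $\varphi_i+\varphi_j$ and support near the crossings. Consequently
\begin{equation}\label{eq_nomeet}
I=O(\lambda^{-\infty})\quad\text{if the four rays have no common point.}
\end{equation}

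On such beams $\cT$ acts as a formal trilinear pseudodifferential operator. The homogeneous terms of its symbol are polynomials in $(\xi_1,\xi_2,\xi_3)$, smooth in $x$, divided by powers of $\prod g(\xi_i+\xi_j)$. For an operator of this kind of degree $l$, we call the restriction $\cA$ of its leading symbol to $X$ the \emph{amplitude}. Suppose the rays have exactly one common point $x$, and their covectors there lie in $X$. Then $\operatorname{Im}\sum\varphi_j$ has a positive definite Hessian at $x$, and stationary phase \cite[Theorem 7.7.5]{Ho1} gives
\begin{equation}\label{eq_sp}
I=c\,\lambda^{-(n+1)/2}\mu^l\Big(\cA(x,\xi)\prod_{j=0}^3b_{0,j}(x)+O(\lambda^{-1})\Big).
\end{equation}
Here we normalize $\varphi_j(x)=0$, and $c\ne0$ depends only on the phases.

Two such operators are \emph{equivalent} on an open set if they give the same asymptotic expansion for all beams meeting there with covectors in $X$. Terms that contain $Pv_i$, or begin with $P$, are equivalent to zero. So by Lemma \ref{lm_X}(b), an operator whose amplitude vanishes on an open set is equivalent there to one of lower degree. If the first is a differential operator, so is the second.

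\begin{lm}\label{lm_inv}
Away from $\overline V$, the class of $\cT$ is unchanged by substitutions
\[
\tilde v=v+N(v,v)+N'(v,v,v)+\cdots,\quad \tilde F=F+S(v,F)+S'(v,v,F)+\cdots,
\]
where $v=u-u^f$ and the terms are multilinear differential operators. Under a contact transformation that keeps $u^f$ a graph, the class changes only by a diffeomorphism and by nonvanishing factors.
\end{lm}

\begin{proof}
Insert $v=\sum\epsilon_iv_i+\sum\epsilon_i\epsilon_jv_{ij}$ and compute modulo the $\epsilon_i^2$. Then $\tilde F=F=\epsilon_1\epsilon_2\epsilon_3\cT$. Hence $\cT=\tilde\cT+P\tilde v_{123}$, where $\tilde v_{123}$ is the coefficient of $\epsilon_1\epsilon_2\epsilon_3$ in $\tilde v$. The Taylor expansion of a contact transformation at $u^f$ is such a substitution, composed with a fixed diffeomorphism and multiplications of $v$ and $F$.
\end{proof}

\subsection{Equations with rigid light cones}
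Suppose a contact transformation, with new independent variables $\tilde x(j^1u)$, makes the equation semilinear. The cones are then fixed in these variables. Differentiating in $u$ gives $Av=KZv$ for local waves $v$, so $A^\flat=0$. We need the converse.

\begin{lm}\label{lm_rigid}
Suppose $A^\flat=0$ near $(x_0,f)\in\cX$, where $x_0\notin\overline V$. Then near $j^2u^f(x_0)$ a contact transformation takes $F=0$ to an equation $g^{ij}(x)u_{ij}+\beta(x,u,\p u)=0$.
\end{lm}

\begin{proof}
By Lemma \ref{lm_jets}, there is a family $u_s=u^{f_s}$, $s\in\R^N$, for which $(x,s)\mapsto j^2u_s(x)$ is a submersion into $\{F=0\}$ near $(x_0,0)$. Put $v_k=\p_{s_k}u_s$. Since $Av_k=KZv_k$, the vector fields $W_k=\p_{s_k}-Zv_k$ preserve the family of conformal classes. Hence, for each $s$, $[W_k,W_l]$ is a conformal Killing field in $x$.

The second derivatives $\p_{s_k}\p_{s_l}u_s$ cancel in this commutator, so it is a bilinear differential expression $\Theta(v_k,v_l)$. We may enlarge the family at will, so $K\Theta(v,v_l)=0$ for all waves $v=Gh$. Since $K(\xi)$ is injective, the proof of Lemma \ref{lm_jets} shows that $\Theta(\cdot,v_l)$ is a multiple of $P$. Thus the $W_k$ commute.

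Let $\tilde x(x,s)$ be their first integrals, with $\tilde x(x,0)=x$. The kernel of the differential of $(x,s)\mapsto j^1u_s(x)$ consists of the $s$-directions with $j^1v(x)=0$. For these $Zv(x)=0$, so $\tilde x$ descends to a function on $J^1M$.

Write $(Zv)^i=z^{ij}\p_jv+z^iv$ and $\theta_i=du_i-u_{ij}dx^j$. The tangent vectors of a level set of $\tilde x$ are given by $dx=-Zv$, $\theta=v$, $\theta_i=\p_iv$, with $j^1v(x)$ arbitrary. For $\xi,\zeta\in Q$, the second order part of $A=KZ+SP$ reads
\[
\frac{\p^2F}{\p u_{ij}\p u_{kl}}\xi_i\xi_j\zeta_k\zeta_l=-2\la\xi,\zeta\ra z^{ij}\zeta_i\xi_j .
\]
So $z^{ij}$ is symmetric, and $d\theta=dx^i\wedge\theta_i$ vanishes on the hyperplanes $\theta=0$ of each level set. These hyperplanes are therefore tangent to a Legendrian foliation. Let $(\tilde x,\tilde u)$ be coordinates on its space of leaves. Then $\theta$ is a nonzero multiple of $d\tilde u-\tilde u_id\tilde x^i$ for some functions $\tilde u_i$, and $(\tilde x,\tilde u,\tilde u_i)$ is a contact transformation.

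In the new variables the cones depend on $\tilde x$ alone. So, over each $1$-jet, the equation is a hypersurface with constant conormal $g^{ij}(\tilde x)$. It is thus semilinear.
\end{proof}

\subsection{Nonvanishing of the amplitude}
We say that $\cA(x,\cdot)$ has an \emph{incoming divisor} if, for some conic hypersurface $\Sigma\subset Q$, it vanishes whenever $\xi_1\in\Sigma$. An \emph{outgoing divisor} is defined with $\xi_0$ in place of $\xi_1$. The amplitudes below are real and symmetric in $\xi_1,\xi_2,\xi_3$, so $\Sigma$ may be taken invariant under conjugation.

\begin{pp}\label{pp_int}
Let $F$ be nowhere linearizable, and let $\cU\subset\cX$ be a nonempty open set on which $x\notin\overline V$. There is $(x,f)\in\cU$ such that, near $x$, $\cT$ is equivalent to an operator with $\cA(y,\cdot)\not\equiv0$ for every $y$. If $A^\flat=0$ on $\cU$, we can also arrange that there is no incoming divisor near $x$, or no outgoing divisor near $x$.
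\end{pp}

\begin{proof}
\emph{Step 1: a residue.} Suppose $B$ has degree $k$, its leading symbol $b$ is not identically zero on $X_2$, and $C$ has degree at most $2k-2$. Then
\[
\cA=C_{2k-2}-\sum\frac{b(\xi_i,\xi_j)\,b(\xi_i+\xi_j,\xi_l)}{2s_{ij}},\qquad\{i,j,l\}=\{1,2,3\}.
\]
At a point of $\overline X$ with $s_{12}=0$, the polynomial $s_{12}s_{13}s_{23}\cA$ equals
\begin{equation}\label{eq_res}
\tfrac12s_{13}^2\,b(\xi_1,\xi_2)\,b(\eta,\xi_3),\qquad\eta=\xi_1+\xi_2 .
\end{equation}
Since $n\ge3$, there are non-orthogonal isotropic planes $\Pi,\Pi'$ meeting in a line $\C\eta$. Take independent $\xi_1,\xi_2\in\Pi$ with sum $\eta$, and $\xi_3\in\Pi'\setminus\C\eta$. Then $s_{13}\ne0$. Move this configuration by $SO(n+1,\C)$. By Lemma \ref{lm_X}(a) and the reality of $b$, both factors $b$ in \eqref{eq_res} are nonzero regular functions on this irreducible group. So their product is nonzero, and $\cA\not\equiv0$.

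\emph{Step 2: $A^\flat\ne0$ somewhere in $\cU$.} Fix $f$ and an open set of $x$ where this holds. If $b$ vanishes on $X_2$ throughout that set, Lemma \ref{lm_X}(a), applied to each bihomogeneous component, gives
\[
b=2\la\xi,\zeta\ra N(\xi,\zeta)+g(\xi)S(\zeta)+g(\zeta)S(\xi).
\]
Here $N$ is symmetric and of degree at most one in each variable, and $\deg S\le2$. A substitution as in Lemma \ref{lm_inv} subtracts from $B(v,w)$ the expression
\[
PN(v,w)-N(Pv,w)-N(v,Pw)+(Pv)Sw+(Pw)Sv .
\]
The new $B$ has lower degree, and still has order at most two in each argument.

Suppose this process reached $B=0$. Then for each wave $v$ the original $B(v,\cdot)$, which is the variation of $P$, would be $[P,N(v,\cdot)]+(Sv)P$ with $N(v,\cdot)$ of first order. Its principal symbol gives $A=KZ$ on waves, and so $A^\flat=0$, a contradiction. Hence we arrive at $b\not\equiv0$ on $X_2$, on a smaller open set.

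Now lower the degree of $C$ as long as it exceeds $2k-2$ and its amplitude vanishes. Either we stop with a nonzero amplitude of degree above $2k-2$, on a smaller open set, or Step 1 applies.

\emph{Step 3: $A^\flat=0$ on $\cU$.} By Lemmas \ref{lm_inv} and \ref{lm_rigid}, we may assume the equation is semilinear. By Lemma \ref{lm_jets}, we can move $(x,f)$ so as to reach any nearby jet. Let primes denote derivatives of $\beta$ in $\p u$. If $\beta'''=0$ and $\beta''$ is a multiple of $g$ on an open set, a substitution $u\mapsto\tilde u(x,u)$ removes $\beta''$ and gives $\beta=a^i(x,u)u_i+c(x,u)$. As the equation is not linear, one of the following holds on some open set of jets:
\[
\begin{array}{lll}
(1)&\beta'''\ne0,&\cA=\beta'''(\xi_1,\xi_2,\xi_3);\\
(2)&\beta'''=0,\ \beta''\notin\R g,&b=\beta''(\xi,\zeta);\\
(3)&\beta''=0,\ a_{uu}\ne0,&\cA=-a_{uu}\cdot\xi_0;\\
(4)&\beta''=0,\ a_{uu}=0,\ a_u\ne0,&b=a_u\cdot(\xi+\zeta);\\
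(5)&\beta''=0,\ a_u=0,\ c_{uuu}\ne0,&\cA=c_{uuu};\\
(6)&\beta''=0,\ a_u=0,\ c_{uuu}=0,\ c_{uu}\ne0,\quad&b=c_{uu}.
\end{array}
\]
Step 1 applies in the even cases. We claim that $\cA$ never has both an incoming divisor $\Sigma$ and an outgoing divisor $\Sigma'$. In particular $\cA\not\equiv0$.

In the even cases, take the configuration of Step 1 generic, so that \eqref{eq_res} is nonzero and $\eta\notin\Sigma\cup\Sigma'$. Then $b(\eta,\cdot)$ is a nonzero affine function on $\Pi'$. By Lemma \ref{lm_X}(b), it vanishes on a line in $\Sigma\cap\Pi'$ and on a line in $-\eta+(\Sigma'\cap\Pi')$. Only the first line contains $0$, so they differ, which is impossible.

In the odd cases, $\cA$ is a polynomial of degree at most three. For each isotropic plane $\Pi$ it vanishes on four different hyperplanes of $\Pi^3\subset\overline X$, hence on all of $\Pi^3$. This excludes (3) and (5). In case (1), the cubic form $\beta'''$ vanishes on $Q$, so $\cA=\sum s_{ij}\ell(\xi_l)$ for a linear form $\ell\ne0$. Then $\cA(\xi_1,\xi_2,-\xi_2)=-2s_{12}\ell(\xi_2)$, so there is no incoming divisor.

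This proves the claim. Having no divisor of a given kind is an open condition, and the proposition follows.
\end{proof}

\section{The recovery of the conformal class}\label{sec_conf}

\begin{lm}\label{lm_transfer}
Suppose three forward rays and one backward ray of $g_1^f$ have exactly one common point $x$, and their covectors there lie in $X$. Then the corresponding rays of $g_2^f$ have a common point.
\end{lm}

\begin{proof}
If $x\in V$, use \eqref{eq_rays}. In any case, \eqref{eq_rays} shows that the forward rays of $g_2^f$ lie on different geodesics. So if $\cT_1$ is equivalent near $x$ to an operator with $\cA(x,\xi)\ne0$, the claim follows from $I_1=I_2$, \eqref{eq_nomeet} and \eqref{eq_sp}.

By Proposition \ref{pp_int} and the irreducibility of $X$, an arbitrarily small change of $(x,f,\xi)$ leads to one of these two situations. Keep the times of the endpoints fixed. The endpoints stay in $V$, and the common point stays unique by transversality and compactness. Having a common point is a closed condition, so we can pass to the limit.
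\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}(a)]
Let $\gamma_1,\gamma_2$ be forward rays on different geodesics, and suppose their first common point $x$ lies in $\D_1^f$. Let $z$ be regular for $x$, with ray $\gamma_0$ not tangent to $\gamma_1$ or $\gamma_2$ at $x$. Such $z$ are dense in $\{\tau_1(x,\cdot)<T\}$.

In the span of these three directions, choose a fourth null direction close to that of $\gamma_1$. It belongs to a forward ray $\gamma_3$. Any three distinct null directions are independent, so the covectors can be scaled to lie in $X$. There is no earlier common point by the choice of $x$, and no later one since $\gamma_0$ is regular.

By Lemma \ref{lm_transfer}, the rays of $g_2^f$ corresponding to $\gamma_1,\gamma_2$ have a first common point $y$, and $(\tau_1(x,z),z)\in J^+(y)$. Thus $y\in\D_2^f$ and $\tau_2(y,\cdot)\le\tau_1(x,\cdot)$. Exchanging the equations gives
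\begin{equation}\label{eq_tau}
\tau_2(y,\cdot)=\tau_1(x,\cdot).
\end{equation}
Every $x\in\D_1^f$ is the first common point of two regular incoming rays. By Lemma \ref{lm_tau} and symmetry, \eqref{eq_tau} defines a bijection $\Phi_f:x\mapsto y$. It is the identity on $V$, because the metrics agree there.

The map is continuous in $(x,f)$. Indeed, along a convergent sequence the images are bounded, and any limit point satisfies \eqref{eq_tau}.

The $z$ that are regular for both $x$ and $y$ form a nonempty open set. Choose $z_0,\dots,z_n$ in it so that the functions $\tau_j(\cdot,z_k)$ are coordinates near $x$ and $y$, respectively. In these coordinates $\Phi_f$ is the identity. So it is a diffeomorphism and depends smoothly on $f$. Finally, $\Phi_f^*d\tau_2(\cdot,z)=d\tau_1(\cdot,z)$. Hence $\Phi_f^*g_2$ vanishes on an open piece of the null cone of $g_1$, and is a positive multiple of $g_1$.
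\end{proof}

The same coordinates show that the derivative of $\Phi_f$ in a direction $h$ is locally bounded by finitely many derivatives of $h$.

\section{The recovery of the lower order terms}\label{sec_lower}

For each $f$, pull the second equation back by $\Phi_f$ and divide it by the conformal factor. Then $P_1$ and $P_2$ have the same principal symbol on $\D=\D_1^f$, and they agree on $V$. Write
\[
P_2-P_1=-2\la\alpha,d\,\cdot\,\ra+q .
\]

\begin{pp}\label{pp_gauge}
Under Assumption \ref{assum}, there is a smooth nonvanishing function $a$ on $\D$, equal to $1$ on $V$, such that $P_2\circ a=aP_1$. Moreover $G_2h=aG_1h$ in $\D$ for all sources $h$.
\end{pp}

The second statement follows from the first by uniqueness for the causal problem in the globally hyperbolic set $\D$, and by density of the sources supported in $(0,T]\times U$. We prove the first one separately under (A1) and (A2).

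\subsection{Two identities}
Differentiate the equality of the conformal classes with respect to $f$, in a direction $h$. This gives
\begin{equation}\label{eq_AY}
A_1G_1h-A_2G_2h=KY,
\end{equation}
where $Y$ is the derivative of $\Phi_f$. Where $h=0$, we may replace $A_j$ by $A_j^\flat$ after changing $Y$.

\begin{lm}\label{lm_Y}
For the waves \eqref{eq_beam} with real phase, \eqref{eq_AY} holds as an identity of formal series, with $Y$ replaced by $e^{\mu\varphi}y$ and $y=\sum_{k\ge0}\mu^{m-1-k}y_k$. Here $m$ is any upper bound for the orders of the $A_j$.
\end{lm}

\begin{proof}
Let $e^{\mu\varphi}\mu^mw_0$ be the leading term on the left. Let $\psi_0$ be a compactly supported section of $E^*$ with $K(d\varphi)^t\psi_0=0$. Since $K(d\varphi)^t$ is onto, there is $\psi\sim\sum\mu^{-k}\psi_k$ with $K^t(e^{-\mu\varphi}\psi)=O(\lambda^{-\infty})$. Pair \eqref{eq_AY} with $e^{-\mu\varphi}\psi$. As $Y$ is polynomially bounded, we obtain $\int\psi_0\cdot w_0=0$. Hence $w_0=K(d\varphi)y_0$. Subtract $K(e^{\mu\varphi}\mu^{m-1}y_0)$ and repeat.
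\end{proof}

By the transport equation, the ratio of the coefficients $b_0$ for $P_2$ and $P_1$ is
\[
r=\exp\int_\gamma\alpha,
\]
where $\gamma$ is the incoming ray. Suppose $A_1^\flat$ has constant order $m\ge0$ on an open set. The leading term in Lemma \ref{lm_Y} and \eqref{eq_N} show that $A_2^\flat$ has the same order there, and that
\begin{equation}\label{eq_sigma}
\sigma_1(\xi)=r(x,\xi)\,\sigma_2(\xi),\qquad\xi\in O_x .
\end{equation}

For the second identity, solve $P_2R=RP_1$ along regular incoming rays by a formal symbol $R=r+r_{-1}+\cdots$ that equals $1$ where the rays start. This is a sequence of transport equations. Acting on Taylor series, $R$ takes the beams of $P_1$ to the corresponding beams of $P_2$. Construct $\tilde R=\tilde r+\tilde r_{-1}+\cdots$ in the same way for the transposes, along regular outgoing rays.

Regular rays through $x$ with covectors in $X$ have no other common point. So $I_1=I_2$ gives an equality of stationary phase expansions at $x$:
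\begin{equation}\label{eq_full}
\int v_0\,\cT_1(v_1,v_2,v_3)\sim\int(\tilde Rv_0)\,\cT_2(Rv_1,Rv_2,Rv_3).
\end{equation}
These covectors fill a nonempty open set of real points of $X$, as the construction of $\gamma_3$ in Section \ref{sec_conf} shows. Suppose $\cT_1$ is equivalent to an operator of degree $l$ on an open set. By \eqref{eq_sp} we can reduce $\cT_2$ to degree $l$ as well, and then
\begin{equation}\label{eq_amp}
\cA_1=\tilde r(\xi_0)\,r(\xi_1)\,r(\xi_2)\,r(\xi_3)\,\cA_2 .
\end{equation}
The next lemma separates the factors.

\begin{lm}\label{lm_sep}
Let $W$ be rational on $X$, and let the functions $\phi_j(\xi_j)$, $0\le j\le3$, be smooth on a nonempty open set of real points of $X$. Assume either that they are nonvanishing and homogeneous of degree $0$ with $\prod\phi_j=W$, or that they are homogeneous of degree $-1$ with $\sum\phi_j=W$. Then on a smaller open set all $\phi_j$ are rational. If $\phi_j$ has a pole along $\Sigma\subset Q$, then $W$ has a pole along $\{\xi_j\in\Sigma\}$.
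\end{lm}

\begin{proof}
Fix a real point where $W$ is regular. Parametrize the null directions in the span of the $\xi_j$ by a quadratic curve $\eta(t)$. By Lagrange's interpolation identity, after scaling $\eta$ we have
\[
\xi_j=\eta(t_j)/\pi_j(t_j),\qquad\pi_j(t)=\prod_{i\ne j}(t-t_i),
\]
and all nearby values of the $t_j$ give points of $X$. Take $t'\ne t_1$ close to $t_1$. Let $\rho$ range over the null rotations that fix $\eta(t')$, near the identity. The map from $\rho\in\R^{n-1}$ to the direction of $\rho\eta(t_1)$ is an inverse stereographic projection, so it is birational.

In the first case, divide $W(\rho\xi)$ by the same expression with $t'$ in place of $t_1$. The quotient is $\phi_1(\rho\eta(t_1))/\phi_1(\eta(t'))$, so $\phi_1$ is rational.

In the second case, $W(\rho\xi)=\sum\pi_j(t_j)\phi_j(\rho\eta(t_j))$. The terms with $j\ne1$ are affine in $t_1$. So $\p_t^2[\pi_1(t)\phi_1(\rho\eta(t))]$, at $t=t_1$, is rational in $\rho$. As the other $t_i$ vary, the polynomials $\pi_1$ span all cubics. We may therefore replace $\pi_1$ by $(t-t_1)^2/2$, and again $\phi_1$ is rational.

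The other indices are treated alike. The last claim follows from Lemma \ref{lm_X}(b), since the other covectors are generic on $\{\xi_j\in\Sigma\}$.
\end{proof}

These formulas depend smoothly on parameters such as $x$.

\subsection{The case (A1)}
A local solution of $P_2\circ a=aP_1$ exists exactly when $d\alpha=0$ and $a^{-1}P_2(a)=P_1(1)$ for $da=a\alpha$. These are two differential identities for the coefficients, and they depend continuously on $(x,f)$. They hold on $V$. To prove them on $\cX$, it suffices to find one point where they hold in each nonempty open $\cU\subset\cX$ on which $x\notin\overline V$. Since $m$ is lower semicontinuous, we may assume it is constant on $\cU$.

\emph{Step 1: $m\ge0$.} By (A1), we may assume that $\sigma_1$ vanishes on no hypersurface. By \eqref{eq_sigma}, $1/r=\sigma_2/\sigma_1$ is rational of degree zero with no polar hypersurface. So $r=a(x)$.

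Replace $P_2,A_2,G_2h$ by $a^{-1}P_2a$, $A_2a$, $a^{-1}G_2h$. The two waves now have the same $b_0$, so $\alpha=0$. Also $\delta A=(A_1-A_2)^\flat$ has order at most $m-1$. Let $e_1$ be the coefficient $b_1$ for $P_2$ minus that for $P_1$. The next term in Lemma \ref{lm_Y} gives
\[
b_0\,[\delta A_{m-1}(\xi)]=e_1\,\sigma_1(\xi)\quad\text{in }\coker K(\xi).
\]
Thus $e_1/b_0$ is rational of degree $-1$ with no polar hypersurface, and so $e_1=0$. The second transport equation now gives $q=0$.

\emph{Step 2: $A_1^\flat=0$.} Take $f$ and an open set of $x$ from Proposition \ref{pp_int}. Suppose there is no incoming divisor. Apply Lemma \ref{lm_sep} to $\cA_2/\cA_1$, using \eqref{eq_amp}. On a smaller set, $r$ and $\tilde r$ are rational and $1/r$ has no polar hypersurface. Hence $r$ is independent of the covector near each $\xi_i$. Call it $a(x)$ near $\xi_1$.

Let $R^0,\tilde R^0$ have rational symbols extending $r,\tilde r$ off the null cone, with $R^0$ a multiplication. Consider
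\[
\cT_1-(\tilde R^0)^t\,\cT_2(R^0\cdot,R^0\cdot,R^0\cdot).
\]
Its symbols are rational, and their only new denominators depend on $\xi_0$ alone. Its amplitude of degree $l$ vanishes by \eqref{eq_amp}. By Lemma \ref{lm_X}(b), it is equivalent to an operator of degree $l-1$ with the same kind of denominators. Let $\cA'$ be the amplitude of that operator.

Modulo multiples of $P_1$, the symbol $R-R^0$ has degree $-1$. Write its leading part on the cone as $r\phi$, and define $\tilde\phi$ likewise. The term of degree $l-1$ in \eqref{eq_full} is
\[
\cA'=\big(\tilde\phi(\xi_0)+\phi(\xi_1)+\phi(\xi_2)+\phi(\xi_3)\big)\cA_1 .
\]
The quotient $\cA'/\cA_1$ has no pole along any set $\{\xi_1\in\Sigma\}$. By Lemma \ref{lm_sep}, $\phi$ is rational of degree $-1$ with no polar hypersurface, so $\phi=0$.

Thus, on an open piece of the cone, $R=a$ modulo multiples of $P_1$ and symbols of degree $-2$. Insert this in $P_2R=RP_1$. The terms of degrees one and zero give $P_2\circ a=aP_1$. If instead there is no outgoing divisor, we argue with $\tilde R$ and take transposes.

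\emph{Step 3: the gauge is global.} We now know that $\alpha$ is closed, so $r$ and $\tilde r$ are locally constant on the regular rays at $x$. We claim that $r$ is the same for all regular incoming rays.

For $x\in V$ we have $r=1$, since the beams agree in $V$. At a point given by Proposition \ref{pp_int}, \eqref{eq_amp} shows that the rational function $\cA_1/\cA_2$ is constant. Given two regular incoming rays, use each in turn as $\gamma_2$, with the same generic $\gamma_0,\gamma_1$ and with $\gamma_3$ close to $\gamma_1$. Then \eqref{eq_amp} shows that the two values of $r$ coincide. The claim follows everywhere by density, since regular rays persist under small changes of $(x,f)$.

So $a(x)=r$ is a smooth function on $\D$ with $da=a\alpha$ and $a=1$ on $V$. This proves Proposition \ref{pp_gauge} under (A1).

\subsection{The case (A2)}
Here $r$ may have poles, and we use unique continuation from $V$. Give the functions $w_1,\dots,w_N$ integer weights $k_i\geq0$, and give $\p^\beta w_i$ the weight $k_i+|\beta|$. Consider a linear differential equation with smooth coefficients whose terms have weight at most $l$. Its \emph{principal row} at $x_0$ is obtained by keeping the terms of weight $l$, freezing the coefficients at $x_0$, and replacing $\p$ by $\kappa$. The following is the usual finite type argument.

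\begin{lm}\label{lm_ft}
Let $w$ satisfy a family of such equations, each in some neighborhood of $x_0$. Suppose that for every $\kappa\in\C^{n+1}\setminus0$ the principal rows have no common nonzero null vector. If $w$ vanishes to infinite order at $x_0$, then $w=0$ near $x_0$.
\end{lm}

\begin{proof}
The quotient of $\C[\kappa]^N$ by the rows is a graded module supported at the origin. By the Nullstellensatz, it vanishes in some large weight $l$. So finitely many differentiated equations express all derivatives of weight $l$ through those of lower weight, at $x_0$ and hence nearby. The derivatives of weight less than $l$ then solve a linear ordinary differential system along each segment from $x_0$.
\end{proof}

Fix $f$, and replace $A_j$ by $A_j^\flat$. Let $\cG\subset\D$ be the open set of points near which there is a smooth $a\ne0$ with
\[
P_2\circ a=aP_1,\qquad(A_1-A_2a)^\flat=0 .
\]
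Then $\sigma_1=a\sigma_2$, so $a$ is unique. Also $V\subset\cG$, with $a=1$. It remains to prove that $\cG$ is closed in $\D$.

\emph{Step 1: normalization.} Let $x_0\in\overline\cG\cap\D$. By \eqref{eq_sigma}, near $x_0$ there are a null covector field $\xi_*$ and a functional $\ell_*$ on $\coker K(\xi_*)$ with $\ell_*\sigma_j(\xi_*)\ne0$ for $j=1,2$. Apply to the second equation the gauge that makes these two functions equal. Put
\[
\delta P=P_1-P_2,\qquad\delta A=(A_1-A_2)^\flat .
\]
Then $\delta P$ has order at most one, $\delta A_j\in N_j^\perp$, and $\ell_*[\delta A_m(\xi_*)]=0$.

Let $w$ consist of the coordinates of $\delta P$ and $\delta A$ in frames of the bundles defined by these conditions. The part of $\delta P$ of order $j$ has weight $2-j$, and $\delta A_j$ has weight $m-j$. Near $x_0$ we have $w=0$ on $\cG$, so $w$ vanishes to infinite order at $x_0$.

\emph{Step 2: the equations.} Take a real phase with $\xi=d\varphi(x_0)$ and $\sigma_1(\xi)\ne0$. Write the two waves as $e^{\mu\varphi}b$ and $e^{\mu\varphi}(b+c)$, with $c=\sum\mu^{-k}c_k$ and $b_0(x_0)=1$. By Lemma \ref{lm_Y},
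\[
P_2(e^{\mu\varphi}c)=\delta P(e^{\mu\varphi}b),\qquad A_2(e^{\mu\varphi}c)+K(e^{\mu\varphi}y)=\delta A(e^{\mu\varphi}b).
\]
The map $(c_k,y_k)\mapsto A_{2,m}(d\varphi)c_k+K(d\varphi)y_k$ is injective near $x_0$. Using a left inverse, we express $c_k,y_k$ recursively as linear differential expressions in $w$ of weight at most $k$. Substitute these back. The coefficients of $\mu^{2-k}$ in the first equation and of $\mu^{m-k}$ in the second become equations for $w$ of weight $k$.

Let $\mathbf A$ be the principal symbol of $A_2$ at $x_0$; its class is $\sigma_1$. Let a pair of complex polynomials $(\delta P,\delta A)$ be a null vector of all the principal rows at some $\kappa\ne0$. Then for each $\xi$ as above there are formal series $c,y$ in $\mu^{-1}$ with
\begin{equation}\label{eq_frozen}
g(\mu\xi+\kappa)\,c=\delta P(\mu\xi),\qquad\mathbf A(\mu\xi+\kappa)\,c+K(\mu\xi+\kappa)\,y=\delta A(\mu\xi).
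\end{equation}

\emph{Step 3: the null vector is zero.} Eliminating $c$ gives the vanishing of certain minors, which are polynomials. By Zariski density, for all $\xi\in Q$ with $\eta=\xi+\kappa\ne0$,
\[
\delta P(\xi)\,\mathbf A(\eta)-g(\eta)\,\delta A(\xi)\in\ran K(\eta).
\]
So $\delta P(\eta-\kappa)\,\sigma_1(\eta)=0$ on the section $\Gamma=\{\eta\in Q:2\la\kappa,\eta\ra=g(\kappa)\}$.

If $g(\kappa)\ne0$, then $\Gamma$ is an irreducible quadric that spans its hyperplane, and its multiples are dense in $Q$. Hence $\sigma_1\not\equiv0$ on $\Gamma$, and the affine function $\delta P(\eta-\kappa)$ vanishes on that hyperplane. If $g(\kappa)=0$, the same conclusion follows from (A2). In both cases
\[
\delta P(\xi)=c_*\big(2\la\kappa,\xi\ra+g(\kappa)\big)
\]
for a constant $c_*$. So $c=c_*$ in \eqref{eq_frozen}, for generic $\xi$.

The leading term of the second equation in \eqref{eq_frozen} now gives $[\delta A_m]=c_*\sigma_1$ on $Q$. Applying $\ell_*$ at $\xi_*$, we get $c_*=0$ and $\delta P=0$. Then $\delta A(\mu\xi)=K(\mu\xi+\kappa)y$. If $\delta A\ne0$, its top nonzero part lies in $N_j$ by \eqref{eq_N}, and also in $N_j^\perp$. Thus $\delta A=0$.

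By Lemma \ref{lm_ft}, $w=0$ near $x_0$. So $x_0\in\cG$, and Proposition \ref{pp_gauge} is proved.

\section{Recovery of the nonlinearity}\label{sec_non}

\begin{proof}[Proof of Theorem \ref{thm_main}(b)]
We return to the original coordinates for the second equation. Let $x_0\in\D_1^f$, and let $f_s$ be a smooth family with $f_0=f$. Define
\[
e_1(x,s)=j^1u_1^{f_s}(x),\qquad e_2(x,s)=j^1u_2^{f_s}(\Phi_{f_s}(x)).
\]
By Lemma \ref{lm_jets}, after enlarging the family both maps are submersions at $(x_0,0)$. The chain rule and Proposition \ref{pp_gauge} give
\[
e_2^*\theta=(d_su_2^{f_s})(\Phi_{f_s}(x))=a\,d_su_1^{f_s}(x)=a\,e_1^*\theta .
\]
In particular $a$ is smooth in $(x,s)$.

Since $\theta$ is a contact form, $\ker de_j$ is the null space of $d(e_j^*\theta)$ restricted to $\ker e_j^*\theta$. This space does not change when the form is multiplied by $a\ne0$. Thus $\ker de_1=\ker de_2$, and locally $e_2=\Psi\circ e_1$ for a contact diffeomorphism $\Psi$.

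The germ of $\Psi$ does not depend on the family, because two families $f_s,f'_{s'}$ are contained in $f_s+f'_{s'}-f$. The same $\Psi$ serves at all nearby $(x,s)$, which is the last claim of the theorem. Over $V$ we have $e_1=e_2$, so $\Psi$ is the identity there. The germs fit together along the submanifold $j^1u_1^f(\D_1^f)$ and map it diffeomorphically onto $j^1u_2^f(\D_2^f)$. They therefore define a diffeomorphism $\Psi_f$ between suitable neighborhoods.

Finally, take a family with $f_s=f$ near $x_0$ for which $(x,s)\mapsto j^2u_1^{f_s}(x)$ is a submersion into $\{F_1=f\}$. It exists by Lemma \ref{lm_jets}. The transformation $\Psi$ takes this jet to $j^2u_2^{f_s}(y)$, where $y=\Phi_{f_s}(x)$. Either $y\notin V$ or $y=x$, and in both cases $f_s(y)=f(y)$. So the image lies in $\{F_2=f\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ac}]
Let $F_j$ be the left side of \eqref{eq_ac}, with $\bar u=0$. Let $U$ be a large ball with $\overline\Omega$ removed. Here $A_j^\flat$ is multiplication by $\p_p\varrho_j\,[\zeta_0^2]$. So (A1) holds, and $F_j$ is nowhere linearizable by the remark before Lemma \ref{lm_rigid}.

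Let $\cS$ be the open set of sources admissible for $F_1$ whose solutions have boundary values in $\mathcal O$. For $f\in\cS$, replace $u_1^f$ inside $\Omega$ by the solution of the second equation with the same Cauchy data. The boundary is noncharacteristic, and the coefficients agree there to infinite order. So the result is smooth, and it is $u_2^f$. Thus $L_1=L_2$ on $\cS$.

Let $\mathcal C$ be a component of $\D_1^f\cap\{t=t_0\}$ that meets $V$. The time slices are totally geodesic for both metrics. Hence $\Phi_f(\mathcal C)$ is a connected, spacelike, totally umbilic hypersurface sharing an open piece with $\{t=t_0\}$. By the Codazzi equation, the normal and the mean curvature of an umbilic hypersurface satisfy a closed system of ordinary differential equations along it. Therefore $\Phi_f(\mathcal C)\subset\{t=t_0\}$.

On $\mathcal C$, the map $\Phi_f$ is Euclidean conformal and is the identity on an open set. By Liouville's theorem it is the identity. So on the union of these components, which is open, $\Phi_f$ is the identity and the conformal factor is $1$. The operators $P_j$ contain no first order spatial derivatives, so $a$ is constant on each $\mathcal C$, and $a=1$. Hence $G_1h=G_2h$ there.

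Extend $p_s$ in $x'$ and cut it off inside the ball. This gives a path $f_s\in\cS$ with $f_0=0$. By compactness, a fixed neighborhood of $x$ lies in the above union for all $f$ near the path. Integrating $G_1h=G_2h$, we obtain $u_1^f=u_2^f$ near $x$ for all $f$ near $f_1$.

By Lemma \ref{lm_jets}, $F_1$ and $F_2$ have the same zero set near $j^2p_1(x)$. Solving both equations for $\Delta p$ gives $F_1=F_2$ near that jet, which is the claim.
\end{proof}

\section{An example of nonuniqueness}\label{sec_cex}

\begin{proof}[Proof of Theorem \ref{thm_cex}]
\emph{Step 1: the equations.} Let $\square=(\p_t+\frac12\p_2)^2-\Delta$, which describes sound in a subsonic wind. In the coordinates
\[
s=t-x^1,\qquad r=t+x^1,\qquad y=(x^2-t/2,\,x^3),
\]
we have $\square=4\p_s\p_r-\Delta_y$. Let $q(s)\not\equiv0$ be smooth and supported in $|s-\frac12|<\delta$. Put
\[
D_\pm=\p_r\pm q,\qquad P_0=\square-4qq'r,\qquad P_\pm=P_0\pm4q' .
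\]
Then $D_+$ and $D_-$ commute, and $[P_0,D_\pm]=\pm4q'D_\pm$. Hence $P_\pm D_\mp=D_\mp P_0$. Define
\[
F_\pm(u)=P_\pm u+\tfrac12D_\mp\big((D_\pm u)^2\big).
\]
These equations agree where $s\notin\supp q$, and
\begin{equation}\label{eq_darboux}
F_\pm(D_\mp\psi)=D_\mp\Big(P_0\psi+\tfrac12(D_+D_-\psi)^2\Big).
\end{equation}

\emph{Step 2: the geometry.} Let $T=1$, and let $U$ consist of the two balls of radius $\epsilon$ centered at $0$ and $\frac32e_2$. Let $W^-$ be the chronological past of $V$ and $W^+$ the causal future of $\overline V$, both computed with sound speed $1+\epsilon$.

As $\epsilon\to0$, the set $W^+\cap W^-$ shrinks to the union of the closed diamonds of the two axes and the null segment $\Gamma=\{(t,\frac32te_2):0\le t\le1\}$. The midpoint $x_*$ of $\Gamma$ lies in neither diamond, because the upstream speed is $\frac12$. On $\Gamma$ we have $s=t$.

Choose a small ball $\mathcal B$ centered at $x_*$ such that the closure of $3\mathcal B$ misses both diamonds. Then take $\delta$ and $\epsilon$ so small that $3\mathcal B$ misses $\overline V$ and
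\begin{equation}\label{eq_thin}
W^+\cap W^-\cap3\mathcal B\cap\{|s-\tfrac12|\le\delta\}\Subset\mathcal B .
\end{equation}
Let $\chi\in C_c^\infty(3\mathcal B)$ equal $1$ on $2\mathcal B$, and set
\[
F_1=F_+,\qquad F_2=(1-\chi)F_++\chi F_-,\qquad\bar u=0 .
\]
For both equations $m=1$ and $\sigma(\xi)=\xi_r[\zeta_r^2]$ at every jet. So they are nowhere linearizable, and $d(\xi)=\xi_r^3$ vanishes on the real null cone only in the direction $ds$.

\emph{Step 3: the data agree.} For small $f$, the solution $u_1=u_1^f$ is supported in $W^+$. In $W^-\cap2\mathcal B\cap\{|s-\frac12|<\delta\}$, solve $D_-\psi=u_1$ along the lines of $\p_r$, with $\psi=0$ where they enter $2\mathcal B$. These lines are causal. So $\psi$ is supported in $W^+$, and hence in $\mathcal B$ by \eqref{eq_thin}.

The bracket in \eqref{eq_darboux} is annihilated by $D_-$ and vanishes initially, so it is zero. Therefore
\[
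u_2=D_+\psi=u_1+2q\psi
\]
solves $F_-(u_2)=0$. Extend $u_2$ by $u_1$ to the rest of $W^-$. It is smooth and small. Where $F_1\ne F_2$ in $W^-\setminus\mathcal B$, it vanishes by \eqref{eq_thin}. Thus $F_2(u_2)=f$ in $W^-$.

For small solutions $W^-$ is a past set, so $u_2=u_2^f$ there by finite speed of propagation. Since $V\subset W^-\setminus\mathcal B$, we get $L_1f=L_2f$.

\emph{Step 4: the equations are not equivalent.} Suppose the conclusion of Theorem \ref{thm_main}(b) held at $f=0$. Both metrics are then the same flat metric, so $\Phi_0$ is the identity by Liouville's theorem. Linearizing the equivalence gives $P_2\circ a=aP_1$ for some nonvanishing $a$. The first order terms force $da=0$, so $P_+=P_-$ on $\D^0\cap2\mathcal B$. But $P_+-P_-=8q'$ does not vanish identically on $\Gamma\cap2\mathcal B\subset\D^0$.
\end{proof}

\end{document}
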